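\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist{topsep=3pt, itemsep=0pt}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Opt}{\mathbf{Opt}}
\newcommand{\load}{\mathsf{load}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\olb}{\textsf{OLBwR}}

\title{Online Unrelated-Machine Load Balancing with Constant Recourse\\ via an Auction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study online makespan minimization on unrelated machines when earlier jobs may be moved. Krishnaswamy, Li and Suriyanarayana showed that the competitive ratio $2+\epsilon$ is attainable with $O(\epsilon^{-5}\log(1/\epsilon)\log n)$ amortized recourse. Their proof maintains a generalized flow and rounds it through a dynamic bipartite matching.

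We give a short, self-contained proof that uses no fractional solution and no rounding. The algorithm is an ascending auction: a job goes to the machine where it is cheapest, and an overloaded machine raises its price until enough jobs leave. The same proof removes the dependence on $n$. It yields a deterministic polynomial-time $(2+\epsilon)$-competitive algorithm with $O(\epsilon^{-2}\log(1/\epsilon))$ amortized recourse.
\end{abstract}

\section{Introduction}
\label{sec:intro}

An online scheduler that can never revise a decision must tolerate badly unbalanced machines, so it is natural to ask how many revisions are needed to stay close to the optimum. The problem of \emph{online unrelated-machine load balancing with recourse} (\olb) makes this question precise. There is a set $M$ of $m$ machines. At time $t=1,\dots,n$, job $t$ arrives and reveals its size $p_{it}\in(0,\infty]$ on each machine $i$. At least one of these sizes is finite, and $\infty$ marks a forbidden machine. The algorithm then outputs a \emph{schedule} $\sigma^{(t)}:[t]\to M$. The \emph{load} of a machine is the total size of its jobs, and the \emph{makespan} is the largest load. A job $j<t$ is \emph{reassigned} at time $t$ if $\sigma^{(t)}(j)\neq\sigma^{(t-1)}(j)$.

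\begin{definition}[Competitive ratio and amortized recourse]
Write $\Opt^t$ for the smallest makespan of a schedule of $[t]$. An algorithm is \emph{$\alpha$-competitive with $\beta$-amortized recourse} if, for every $t$, the makespan of $\sigma^{(t)}$ is at most $\alpha\,\Opt^t$ and at most $\beta t$ reassignments occur up to time $t$.
\end{definition}

Without recourse, the best competitive ratio is $\Theta(\log m)$~\cite{ANR95,AAFPW97}. Gupta, Kumar and Stein~\cite{GKS14} obtained the ratio $O(\log\log mn)$ with constant amortized recourse for restricted assignment, where $p_{ij}\in\{p_j,\infty\}$. For unrelated machines, the main theorem of Krishnaswamy, Li and Suriyanarayana~\cite{KLS23} gives an efficient deterministic $(2+\epsilon)$-competitive algorithm with $O(\epsilon^{-5}\log(1/\epsilon)\log n)$ amortized recourse. They also give a randomized $O(\log\log n/\log\log\log n)$-competitive algorithm with constant amortized recourse. We prove the following theorem, which implies both of these results.

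\begin{theorem}
\label{thm:main}
For every $\epsilon\in(0,1/2]$, \olb{} has a deterministic $(2+\epsilon)$-competitive algorithm with $O\left(\frac{\log(1/\epsilon)}{\epsilon^2}\right)$-amortized recourse. Its running time is polynomial in the input size and $1/\epsilon$.
\end{theorem}

To our knowledge, a constant ratio together with constant amortized recourse was not previously known, even for restricted assignment. The proof relies on no outside result.

\subsection{Our Techniques, at a High Level}

The proof in~\cite{KLS23} has four parts: an online algorithm for generalized flow, which supplies fractional schedules; a dynamic two-level version of the Shmoys--Tardos grouping~\cite{ST93}; a bipartite matching maintained by short augmenting paths, whose length causes the factor $\log n$; and a reduction to the case of a known optimum. We replace the first three parts by one auction on whole jobs.

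\medskip\noindent{\bf The Auction.}
Suppose that makespan $T$ is achievable. Each machine $i$ has a price $y_i$ per unit of load. A job $j$ picks the machine minimizing $p_{ij}y_i$ among those with $p_{ij}\le T$, and is willing to stay until its cost there has risen by $1$. A machine with load above $(2+\epsilon)T$ raises its price and evicts the jobs that reach their limit.

An eviction removes at most $T$ load, so every machine with a positive price has load at least $(1+\epsilon)T$. Thus the jobs together pay at least $(1+\epsilon)T\sum_i y_i$. In a schedule of makespan $T$ they would pay at most $T\sum_i y_i$, and each job overpays by at most $1$. Hence $T\sum_i y_i\le n/\epsilon$. Finally, every eviction uses up one unit of cost increase, and the total cost increase is $O(T\sum_i y_i)$. So there are $O(n/\epsilon)$ evictions.

\medskip\noindent{\bf The Unknown Optimum.}
Too many evictions certify that $T$ is too small, and we then restart with a larger $T$. To keep old jobs out of most restarts, we freeze them, as in~\cite{KLS23}. A frozen job returns to a machine that our own algorithm gave it earlier, so neither an LP solver nor an offline approximation algorithm is needed.

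\subsection{Related Work}

The ingredients of the auction have clear precedents. Ascending prices with an additive slack, as in Lemma~\ref{lem:invariants}(c), come from Bertsekas's auction algorithm for the assignment problem~\cite{Ber88}. Khosla and Anand~\cite{KA16} analyze a related label-and-evict rule for unit-size items. The rule by which a single machine evicts, and its reading as rent charged in proportion to size, are those of the caching algorithms \textsc{Landlord} of Young~\cite{You02} and GreedyDual-Size of Cao and Irani~\cite{CI97}. Bounding monotone prices by duality, using slack in the capacities, is how~\cite{GKS14,KLS23} analyze online flows, and Lemma~\ref{lem:prices} is the counterpart of that step. Our contribution is to combine these ideas directly on integral schedules, where the extra $T$ of capacity does the work of rounding.

Bhattacharya, Buchbinder, Levin and Saranurak~\cite{BBLS23} give another way to maintain fractional schedules, which also handles departures, and then apply the rounding of~\cite{KLS23}. Berndt, Eberle and Megow~\cite{BEM22} extend the bound of~\cite{GKS14} to general reassignment costs. Offline, the factor $2$ is due to Lenstra, Shmoys and Tardos~\cite{LST90}; see~\cite{GMW07} for a combinatorial algorithm and~\cite{Li23} for a $(2+\epsilon)$-approximation in nearly linear time. The results of~\cite{KLS23} on generalized flow and $b$-matching are of independent interest, and we neither use nor reprove them.

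\paragraph{Organization:} Section~\ref{sec:auction} analyzes the auction for a fixed target $T$. Section~\ref{sec:lb} removes the need to know $T$ and proves Theorem~\ref{thm:main}.

\paragraph{Notations} We write $[t]=\{1,\dots,t\}$, and $\load_i$ for the current load of machine $i$ in an auction. Throughout, $\epsilon\in(0,1/2]$, and we may assume that $1/\epsilon$ is an integer. Ties are broken by smallest index.

\section{Online Load Balancing with a Fixed Target}
\label{sec:auction}

Fix a \emph{target} $T\ge0$, which may be too small. Jobs are inserted one at a time, and $J$ denotes the set of jobs inserted so far, including the one being processed. This section establishes the following guarantee.

\begin{theorem}
\label{thm:auction}
There is a deterministic procedure, the \emph{auction with target $T$}, that on each insertion either returns a schedule of $J$ or aborts for good. It has the following properties.
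\begin{enumerate}[label=(\roman*)]
\item Whenever it returns a schedule, the makespan is at most $(2+\epsilon)T$, and the total number of reassignments so far is at most $4|J|/\epsilon$.
\item If it aborts, then $J$ has no schedule of makespan at most $T$.
\item It performs $O(|J|(m+|J|)/\epsilon)$ arithmetic operations in total.
\end{enumerate}
\end{theorem}

\subsection{The Online Algorithm}

Machine $i$ is \emph{eligible} for job $j$ if $p_{ij}\le T$. The auction keeps a partial schedule, initially empty, a \emph{price} $y_i$ for each machine, initially $0$, and a \emph{bid} $b_j$ for each placed job. All of these persist from one insertion to the next. Algorithm~\ref{alg:auction} describes an insertion.

\begin{algorithm}[ht]
\caption{Inserting a job $j_0$ into the auction with target $T$}
\label{alg:auction}
\begin{algorithmic}[1]
\State \textbf{if} no machine is eligible for $j_0$ \textbf{then} abort \label{line:abort1}
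\State $W\gets\{j_0\}$ \Comment{the jobs waiting to be placed}
\While{$W\neq\emptyset$} \label{line:outer}
  \State remove a job $j$ from $W$, and let $i$ be an eligible machine for $j$ minimizing $p_{ij}y_i$ \label{line:choose}
  \State place $j$ on $i$ with the bid $b_j\gets y_i+1/p_{ij}$
  \While{$\load_i>(2+\epsilon)T$}
    \State let $j'$ be a job on $i$ with the smallest bid
    \State set $y_i\gets b_{j'}$, then \emph{evict} $j'$ from $i$ and add it to $W$
    \State \textbf{if} the auction has made more than $4|J|/\epsilon$ evictions in total \textbf{then} abort \label{line:abort2}
  \EndWhile
\EndWhile
\end{algorithmic}
\end{algorithm}

\subsection{Analysis of the Online Algorithm}

The three lemmas below hold at every moment, including in the middle of an insertion.

\begin{lemma}
\label{lem:invariants}
The auction maintains the following invariants.
\begin{enumerate}[label=(\alph*)]
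\item Prices never decrease, and $y_i\le b_j$ for every job $j$ on machine $i$.
\item Every machine has $\load_i\le(3+\epsilon)T$. If $y_i>0$, then $\load_i\ge(1+\epsilon)T$.
\item If $j$ is on $i$, and $i'$ is eligible for $j$, then $p_{ij}y_i\le p_{i'j}y_{i'}+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A new bid exceeds the price of its machine, and a price changes only by being set to the smallest bid on its machine.

(b) Each iteration of Loop~\ref{line:outer} starts with all loads at most $(2+\epsilon)T$ and places one job, of size at most $T$. This gives the upper bound. A price can become positive only while its machine has load above $(2+\epsilon)T$. The load decreases only through evictions, and each of them starts from a load above $(2+\epsilon)T$ and removes at most $T$. This gives the lower bound.

(c) Let $\bar y$ be the price vector when $j$ was last placed. By (a) and the choice in Step~\ref{line:choose},
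\[
p_{ij}y_i\le p_{ij}b_j=p_{ij}\bar y_i+1\le p_{i'j}\bar y_{i'}+1\le p_{i'j}y_{i'}+1. \qedhere
\]
\end{proof}

\noindent{\bf Bounding evictions by prices.}

\begin{lemma}
\label{lem:evictions}
The number of evictions so far is at most $(3+\epsilon)T\sum_i y_i$.
\end{lemma}

\begin{proof}
Whenever $y_i$ rises by $\delta$, charge a rent of $p_{ij}\delta$ to every job $j$ on $i$, including the job about to be evicted. These charges add up to $\load_i\cdot\delta\le(3+\epsilon)T\delta$, so the total rent is at most $(3+\epsilon)T\sum_i y_i$. Each eviction ends a stay of some job $j$ on some machine $i$. During that stay $y_i$ rose from $b_j-1/p_{ij}$ to $b_j$, so the rent charged to $j$ for it is exactly $1$.
\end{proof}

\noindent{\bf Bounding prices using a feasible schedule.}

\begin{lemma}
\label{lem:prices}
If $J$ has a schedule of makespan at most $T$, then $T\sum_i y_i\le|J|/\epsilon$.
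\end{lemma}

\begin{proof}
Let $\sigma^*$ be such a schedule, and note that $\sigma^*(j)$ is eligible for every $j\in J$. Let $\sigma$ be the auction's partial schedule, and let $S\subseteq J$ be the set of jobs it currently places. By parts (b) and (c) of Lemma~\ref{lem:invariants},
\[
(1+\epsilon)T\sum_i y_i
\le\sum_i\load_i\,y_i
=\sum_{j\in S}p_{\sigma(j)j}\,y_{\sigma(j)}
\le\sum_{j\in S}\big(p_{\sigma^*(j)j}\,y_{\sigma^*(j)}+1\big)
\le T\sum_i y_i+|J|.
\]
Subtract $T\sum_i y_i$ from both sides and divide by $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:auction}]
Part (i) follows from the loop conditions and Step~\ref{line:abort2}, since a job changes machines only after being evicted. For (ii), suppose that $J$ has a schedule of makespan at most $T$. Then Step~\ref{line:abort1} does not abort. By Lemmas~\ref{lem:evictions} and~\ref{lem:prices}, the number of evictions is at most $(3+\epsilon)|J|/\epsilon\le4|J|/\epsilon$, so Step~\ref{line:abort2} does not abort either. For (iii), there are at most $4|J|/\epsilon+1$ evictions, and at most $|J|$ more placements than evictions. Each placement or eviction takes $O(m+|J|)$ operations.
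\end{proof}

\section{Online Load Balancing with an Unknown Optimum}
\label{sec:lb}

We now prove Theorem~\ref{thm:main}. We obtain the ratio $2+6\epsilon$, and then replace $\epsilon$ by $\epsilon/6$.

\subsection{Description of the Algorithm}

The algorithm runs in \emph{phases} $k=0,1,2,\dots$. Phase $k$ simulates an auction $\calA_k$ with target $T_k$, and ends when that auction aborts. Several phases may begin within one time step. Let
\[
D=\left\lceil\log_{1+\epsilon}\frac{6}{\epsilon^2}\right\rceil=O\left(\frac{\log(1/\epsilon)}{\epsilon}\right).
\]
The \emph{label} $\ell(j)$ of job $j$ is the phase in which $\sigma^{(j)}$ is output. Once that phase is over, the \emph{home} of $j$ is its machine in the last schedule output during that phase. In phase $k$, a job is \emph{frozen} if its label is at most $k-D$. All other jobs that have arrived are \emph{active}, including a new job that has no label yet.

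\begin{algorithm}[ht]
\caption{Online load balancing with recourse}
\label{alg:main}
\begin{algorithmic}[1]
\State $k\gets0$, $T_0\gets0$, and let $\calA_0$ be an empty auction with target $0$
\For{$t\gets1$ to $n$}
  \State insert $t$ into $\calA_k$
  \While{$\calA_k$ has aborted}
    \State $k\gets k+1$, then $T_k\gets\max\{(1+\epsilon)T_{k-1},\ \min_i p_{it}\}$
    \State start an empty auction $\calA_k$ with target $T_k$
    \State insert the active jobs of $[t]$ into $\calA_k$ one by one, stopping if it aborts
  \EndWhile
  \State $\ell(t)\gets k$
  \State output $\sigma^{(t)}$, which places active jobs as $\calA_k$ does and frozen jobs at their homes
\EndFor
\end{algorithmic}
\end{algorithm}

Every time step terminates. Indeed, the targets are positive from $T_1$ on and grow geometrically, and by Theorem~\ref{thm:auction}(ii) an auction with target at least $\Opt^t$ cannot abort at time $t$.

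\subsection{Analysis of Competitive Ratio and Recourse}

\begin{lemma}
\label{lem:ratio}
If $\sigma^{(t)}$ is output in phase $k$, its makespan is at most $(2+2\epsilon)T_k\le(2+6\epsilon)\Opt^t$.
\end{lemma}

\begin{proof}
The active jobs put load at most $(2+\epsilon)T_k$ on each machine. Now consider a label $h\le k-D$. The homes of the jobs with label $h$ all come from one schedule returned by $\calA_h$. These jobs therefore put load at most $3T_h\le3(1+\epsilon)^{h-k}T_k$ on each machine. Summing over $h$, the frozen load of a machine is at most
\[
3T_k\sum_{r\ge D}(1+\epsilon)^{-r}=\frac{3(1+\epsilon)}{\epsilon}(1+\epsilon)^{-D}\,T_k\le\epsilon T_k .
\]
This proves the first bound.

Job $1$ makes $\calA_0$ abort, so $k\ge1$, and phase $k$ began at some time $s\le t$ at which $\calA_{k-1}$ aborted. Theorem~\ref{thm:auction}(ii) gives $T_{k-1}<\Opt^s$, and clearly $\min_i p_{is}\le\Opt^s$. Hence $T_k\le(1+\epsilon)\Opt^s\le(1+\epsilon)\Opt^t$. The second bound follows because $2(1+\epsilon)^2\le2+6\epsilon$.
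\end{proof}

\begin{lemma}
\label{lem:recourse}
At most $(1+4/\epsilon)Dt$ reassignments occur up to time $t$.
\end{lemma}

\begin{proof}
Let $N_k$ be the number of jobs $j\in[t]$ with $k-D<\ell(j)\le k$. Each job is counted for $D$ values of $k$, so $\sum_k N_k=Dt$. It suffices to show that the time steps in $[t]$ that start in phase $k$ cause at most $(1+4/\epsilon)N_k$ reassignments.

First take the steps that also end in phase $k$. All their reassignments are made by $\calA_k$. At the end of the last such step, $\calA_k$ has not aborted and holds at most $N_k$ jobs. By Theorem~\ref{thm:auction}(i), these steps cause at most $4N_k/\epsilon$ reassignments.

At most one step starts in phase $k$ and ends in a later phase. Jobs that were frozen in phase $k$ stay at their homes, so this step reassigns at most $N_k$ jobs.
\end{proof}

\noindent{\bf Running Time.}
Suppose that time step $t$ starts in phase $k$ and opens phase $k+1$. Adding job $t$ to $\sigma^{(t-1)}$ (the empty schedule if $t=1$) on its fastest machine shows, by Lemma~\ref{lem:ratio}, that $\Opt^t\le4T_k+\min_i p_{it}\le5T_{k+1}$. So each step opens at most $1+\lceil\log_{1+\epsilon}5\rceil=O(1/\epsilon)$ phases, and there are $O(n/\epsilon)$ phases overall. Each takes polynomially many operations by Theorem~\ref{thm:auction}(iii). Every price or bid is a sum of $O(n/\epsilon)$ terms of the form $1/p_{ij}$, and every positive target equals $(1+\epsilon)^r p_{ij}$ for some $i,j$ and some $r=O(n/\epsilon)$. Thus all numbers have polynomial bit length.

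\medskip
Since $(1+4/\epsilon)D=O(\epsilon^{-2}\log(1/\epsilon))$, Lemmas~\ref{lem:ratio} and~\ref{lem:recourse} complete the proof of Theorem~\ref{thm:main}.

\end{document}
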